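\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\oP}{o_{\P}}

\title{The giant component of random planar graphs\\ with a prescribed degree sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given positive integers $d_1,\dots,d_n$, we sample a simple planar graph uniformly at random amongst those with these degrees. When no degree is macroscopic, we prove that its largest component has $\sum_v \beta d_v/(1+\beta d_v)+o(n)$ vertices, where $\beta$ solves $\sum_v d_v(d_v-2)/(1+\beta d_v)=0$. There are two phase transitions: $\beta=0$ up to the Molloy--Reed threshold, and $\beta=\infty$ once the average degree reaches $2$. We deduce that, whenever the sum of the degrees different from $2$ tends to infinity, planarity has no effect on the existence of a giant component, although it changes its size.

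The proof uses no enumeration. It relies on switchings and on a bound for long chains of small edge-cuts which holds for every degree sequence. It applies to any class of graphs defined by excluding $3$-connected minors.
\end{abstract}

\section{Introduction}

This paper is concerned with the components of a large random planar graph in which the degree of every vertex is fixed in advance. The giant component is well understood under either of these two constraints alone, and we determine it when both are imposed. We start by defining the model.

\subsection{Model and notation}

Fix a non-empty family of $3$-connected graphs, and let $\cG$ be the class of finite multigraphs which contain none of them as a minor. The main example is the class of planar graphs. Others are the $K_t$-minor-free graphs for $t\ge4$. The letter $C$ denotes constants which depend only on $\cG$ and may change from line to line.

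For every $n$ we are given positive integers $d_1,\dots,d_n$, which may depend on $n$. We always assume that they are the degrees of at least one simple graph in $\cG$ on $\{1,\dots,n\}$, and we let $G$ be such a graph chosen uniformly at random. Let $\cC$ be a component of $G$ with the largest number of vertices. We write $n_k$ for the number of vertices of degree $k$, and
\[m=\frac12\sum_v d_v,\qquad \Delta=\max_v d_v,\qquad M=\sum_{v:\,d_v\ne2}d_v.\]
We assume that $M>0$. By a theorem of Mader~\cite{Mad}, simple graphs in $\cG$ have bounded average degree, so $M\le 2m\le Cn$. The notation $\oP(a_n)$ stands for a random variable whose ratio to $a_n$ tends to $0$ in probability.

The answer is expressed through the function
\[\Phi(x)=\sum_v d_v(d_v-2)\,\frac{1+2x}{1+xd_v},\qquad x\in[0,\infty].\]
Each term with $d_v\neq2$ is strictly decreasing in $x$, and $\Phi(\infty)=4(m-n)$. Set $\beta=0$ if $\sum_v d_v(d_v-2)\le0$, set $\beta=\infty$ if $m\ge n$, and otherwise let $\beta$ be the unique zero of $\Phi$. Finally put
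\[\rho_k=\frac{\beta k}{1+\beta k},\]
with $\rho_k=1$ when $\beta=\infty$.

\subsection{Main results}

For unconstrained graphs with given degrees, Molloy \& Reed~\cite{MR1,MR2} showed under regularity assumptions that a giant component appears when $n^{-1}\sum_v d_v(d_v-2)$ becomes positive, and they computed its size; see also~\cite{JL,BR}. Joos, Perarnau, Rautenbach \& Reed~\cite{JPRR} found the criterion for its existence under the sole assumption $M\to\infty$. For planar graphs in which only the numbers of vertices and edges are fixed, Kang \& {\L}uczak~\cite{KL} discovered two critical periods, at $m\approx n/2$ and $m\approx n$. Their work was extended to surfaces in~\cite{KMS}, and forests had been treated by {\L}uczak \& Pittel~\cite{LP}.

To our knowledge, the Molloy--Reed problem for planar graphs was open above the threshold, even for bounded degrees. Planarity is then a very unlikely event, so results on unconstrained graphs do not transfer, and no enumeration of planar graphs with a general degree sequence is available.

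\begin{thm}\label{thm:main}
Suppose that $\Delta=o(M)$. Then
\[|\cC|=\sum_{v=1}^n\frac{\beta d_v}{1+\beta d_v}+\oP(n),\]
and the second largest component has $\oP(n)$ vertices. Moreover, for every fixed $k$, the component $\cC$ contains $\rho_kn_k+\oP(n)$ vertices of degree $k$.
\end{thm}

There is no moment assumption, and almost all vertices may have degree $2$. The condition $\Delta=o(M)$ cannot be dropped, as we show in Section~\ref{sec:criterion}.

For example, suppose that a proportion $p$ of the vertices have degree $3$ and the others have degree $1$. Then $|\cC|/n$ tends to $0$ if $p\le1/4$, to $4p-1$ if $1/4\le p\le1/2$, and to $1$ if $p\ge1/2$. Without planarity, the limit is equivalent to $2(4p-1)$ as $p\downarrow1/4$ and equals $22/27$ at $p=1/2$. So planarity first halves the giant component and later enlarges it.

The equation $\Phi(\beta)=0$ can be written $\sum_k(1-\rho_k)n_k\,k(k-2)=0$. For bounded degrees, this says that between the two transitions the degree sequence left outside $\cC$ stays at the Molloy--Reed threshold. A similar criticality is known when only the number of edges is fixed~\cite{LP,KL,KM}.

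For the existence of a giant component we need no assumption on $\Delta$. Following~\cite{JPRR}, order the degrees increasingly, let $j$ be the first index such that $\sum_{i\le j}d_i(d_i-2)>0$, with $j=n$ if there is none, and set $R=\sum_{i\ge j}d_i$. It is proved there that, when $M\to\infty$, the unconstrained graph has no giant component if $R/M\to0$ and has one if $\liminf R/M>0$. The same criterion holds in $\cG$.

\begin{cor}\label{cor:criterion}
Suppose that $M\to\infty$. Then $|\cC|/n\to0$ in probability if and only if $R/M\to0$, and $n/|\cC|$ is tight if and only if $\liminf R/M>0$.
\end{cor}

Beyond the second transition, a mild condition on the large degrees gives a much sharper conclusion.

\begin{thm}\label{thm:connected}
For all $\varepsilon>0$ and $D\ge3$ there exists $\lambda=\lambda(\varepsilon,D,\cG)$ such that, whenever
\[\sum_{v:\,d_v\le D}(d_v-2)-\sum_{v:\,d_v>D}d_v\ge\varepsilon n,\]
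we have $\E[n-|\cC|]\le\lambda$ and $\P(G\text{ is connected})\ge \mathrm e^{-\lambda}$.
\end{thm}

This covers all uniformly integrable degree sequences with $\liminf m/n>1$. It is an analogue of the connectivity theorem of McDiarmid, Steger \& Welsh~\cite{MSW}. The closest earlier result is due to Dowden~\cite{Dow}, who considers planar graphs with bounds on the minimum and maximum degrees, which includes regular graphs. For cubic and $4$-regular planar graphs the limiting probability is known by enumeration~\cite{NRR1,NRR2}.

\subsection{Strategy of the proof and further discussion}

We use switchings, a method which goes back to McKay~\cite{McK}. A general switching destroys planarity, so we only perform those which act across cuts of at most two edges. As in~\cite{JPRR}, we first suppress the vertices of degree $2$.

In Section~\ref{sec:prelim} we deduce from an edge-separator theorem that the resulting multigraph cannot have both many components and many independent cycles. In Section~\ref{sec:chains} we prove that long chains of small cuts are rare, because a piece of such a chain can be moved inside a bead of another in too many ways. This implies that there is at most one giant component, which settles the case $m\ge n$.

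Section~\ref{sec:giant} treats the case $m<n$. Exchanging pendant trees forces their empirical law, a fringe distribution in the sense of Aldous~\cite{Ald}, to be a Galton--Watson law. The second moment computation there is the one used by Chatterjee~\cite{Cha} for exchangeable pairs. A vertex of degree $k$ is the root of $k$ small pendant trees if its component is small, and of just one otherwise. This is why its odds of lying in the giant component are proportional to $k$. The constant $\beta$ is then fixed by counting components.

Some assumption on the excluded minors is needed. The graphs whose blocks have at most four vertices form a minor-closed class with $2$-connected excluded minors, and its only cubic members are disjoint unions of copies of $K_4$. We do not study the critical windows.

\section{Preliminaries on minors and switchings}\label{sec:prelim}

\subsection{Two properties of the class}

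\begin{lem}\label{lem:closure}
The class $\cG$ is closed under disjoint unions, under subdividing edges, and under adding an edge between two components. It is also closed under replacing two edges $uv$ and $xy$ which lie in different components by $uy$ and $xv$.
\end{lem}

\begin{proof}
Recall that if two graphs are glued along at most one vertex, or along an edge, then every $3$-connected minor of the result is a minor of one of them. All the operations are obtained by such gluings, followed by deletions, using single edges, triangles and $4$-cycles. For the last one, glue the $4$-cycle $uvxy$ to one component along $uv$ and to the other along $xy$, after subdividing these edges if they are loops.
\end{proof}

We use the following theorem, due to Diks, Djidjev, S\'ykora \& Vr\v{t}o~\cite{DDSV} for planar graphs and to Joret, Lochet \& Seweryn~\cite{JLS} in general. \emph{A simple $K_t$-minor-free graph with $N\ge2$ vertices and maximum degree at most $D$ has a set of $O_t(\sqrt{DN})$ edges whose deletion leaves components with at most $N/2$ vertices.}

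\begin{lem}\label{lem:separator}
Let $s\ge1$. From a multigraph in $\cG$ with $p$ edges and maximum degree at most $D$, one can delete at most $Cp\sqrt{D/s}$ edges so that every remaining component has at most $s$ edges.
\end{lem}

\begin{proof}
Discard isolated vertices and subdivide each edge twice. This gives a simple graph in $\cG$ with at most $4p$ vertices. Apply the separator theorem repeatedly to the components with more than $s$ vertices. When a component with $N$ vertices is split, charge $C\sqrt{D/N}$ to each of them. The charges to a given vertex grow geometrically, so they sum to at most $C\sqrt{D/s}$. Finally delete each original edge whose subdivision has been cut.
\end{proof}

\subsection{The reduced multigraph}

Give each vertex $v$ a set of $d_v$ numbered half-edges, and let $\Omega$ be the set of pairings of all half-edges which produce a simple graph in $\cG$. Each graph arises from $\prod_vd_v!$ pairings, so we may take $G$ uniform in $\Omega$. We repeatedly use the following double counting. If each $G\in\Omega$ admits at least $a(G)$ operations with result in $\Omega$, and each $G\in\Omega$ is the result of at most $b(G)$ operations, then $\E[a(G)]\le\E[b(G)]$.

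Let $H$ be the multigraph obtained from $G$ by deleting the components which are cycles and suppressing the other vertices of degree $2$. It belongs to $\cG$, it has no vertex of degree $2$, and its $M$ half-edges do not depend on $G$. The \emph{volume} $\vol(A)$ of a set of vertices of $H$ is the sum of their degrees. Let $A_1$ be a component of $H$ of largest volume. Let $\kappa$ be the number of components of $H$, and $r$ its cycle rank, that is, the number of edges outside a maximal spanning forest. Then
\begin{equation}\label{eq:euler}
r-\kappa=m-n.
\end{equation}

We name an oriented edge of $H$ by the half-edge at its tail, and write $\bar e$ for the reversal of $e$. An oriented edge of $H$ corresponds to an oriented path in $G$. To \emph{permute the heads} of some oriented edges, carried by distinct edges of $H$, we cut the last edge of each of these paths and join the loose ends to the permuted head half-edges. The oriented edges keep their names, and the inverse permutation restores $G$. By Lemma~\ref{lem:closure}, exchanging the heads of two edges in different components always gives an element of $\Omega$.

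The next lemma lets us return from $H$ to $G$. For a component $A$ of $H$, put $v_A=\vol(A)/M$, and let $N(A)$ be the number of vertices of degree $2$ of $G$ on its edges.

\begin{lem}\label{lem:two}
Suppose that $M\to\infty$. The components of $G$ which are cycles contain $\oP(n)$ vertices in total. Moreover there is a random variable $\xi=\oP(n)$ such that, for all components $A$ of $H$,
\[|N(A)-n_2v_A|\le Cn\min\{r/M,\,v_A,\,1-v_A\}+\xi
\qquad\text{and}\qquad N(A)\ge\tfrac12(n_2-M)v_A-\xi.\]
\end{lem}

\begin{proof}
Let $Y$ be the number of vertices in cycle components. Open one of these cycles at an oriented edge ($2Y$ choices) and insert it in the last edge of the path of an oriented edge of $H$ ($M$ choices). This can be undone given the half-edge after which the insertion starts. Hence $\E[Y]\le m/M=o(n)$.

Let $Z$ be the set of edges of $H$ which have a parallel edge and are not subdivided in $G$. Since $G$ is simple, $Z$ contains at most one edge of each parallel class. So $|Z|\le r$, and $Z$ contains at most half of the edges of each component. The number $p$ of edges outside $Z$ is thus at least $M/4$, and the proportion $a_A$ of them which lie in $A$ satisfies
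\[v_A/2\le a_A\le2v_A,\qquad 1-a_A\le2(1-v_A),\qquad |a_A-v_A|\le4r/M.\]
For $e\notin Z$, put $\mu_e=2$ if $e$ is a loop, $\mu_e=1$ if it is not a loop but has a parallel edge, and $\mu_e=0$ otherwise. Let $\mu(A)$ and $\mu$ be the sums of these numbers over $A$ and over $H$. Then $\mu(A)\le\vol(A)$ and $\mu\le2r$.

Condition on $H$, on $Z$ and on the cycle components. The numbers of vertices on the edges $e\notin Z$, decreased by $\mu_e$, form a uniform composition of $N=n_2-Y-\mu$ into $p$ non-negative parts. Therefore $N(A)$ has conditional mean $\mu(A)+Na_A$ and conditional variance $N(N+p)a_A(1-a_A)/(p+1)$. These variances sum to at most $4n^2/M+n$, so by Chebyshev's inequality
\begin{equation}\label{eq:load}
\max_A\big|N(A)-\mu(A)-(n_2-\mu)a_A\big|=\oP(n).
\end{equation}
Both claims follow, since $\mu\le M\le Cn$ and $|\mu(A)-\mu a_A|\le2\min\{r,Mv_A,M(1-v_A)\}$.
\end{proof}

\subsection{Cycles against components}

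\begin{prop}\label{prop:dichotomy}
If $\Delta=o(M)$, then $\min\{r,\kappa\}=\oP(M)$.
\end{prop}

\begin{proof}
Fix $\varepsilon>0$ and $\delta\in(0,\varepsilon/3)$, put $k=\lceil\varepsilon M\rceil$, and consider $G$ such that $r,\kappa\ge2k$. By Lemma~\ref{lem:separator}, for $n$ large there is a set $F$ of at most $k$ edges such that each component of $H-F$ has at most $\delta M$ edges. Fix oriented edges $e_1,\dots,e_k$ on distinct edges of $H-F$ outside a maximal spanning forest of $H-F$. Fix also oriented edges $f_1,\dots,f_k$ in $k$ distinct components of $H$ which contain no $e_i$. For each of the $k!$ permutations $\tau$, exchange the heads of $e_i$ and $f_{\tau(i)}$ for $i=1,\dots,k$ in turn. Each exchange involves two different components, so the result is in $\Omega$.

We bound the number of ways to obtain a given result. Record for each half-edge whether it was the tail of some $e_i$, the head of some $e_i$, a half of an edge of $F\cup\{f_1,\dots,f_k\}$, or none of these. There are at most $4^M$ records. The result and the record determine the multigraph $H-F-\{e_i,f_i:i\le k\}$. In it, the component of the tail of $e_i$ has the same vertices as in $H-F$. This component contains the old head of $e_i$, and at most $\delta M$ old heads of the $e_j$ in all. Once the old head of each $e_i$ is chosen, we know which oriented edge has received it, and we recover $G$ and $\tau$. Hence
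\[\P(r,\kappa\ge2k)\le\frac{4^M(\delta M)^k}{k!}\le\big(4\,(\mathrm e\delta/\varepsilon)^{\varepsilon}\big)^M,\]
which tends to $0$ if $\delta$ is small enough.
\end{proof}

\section{Long chains of small cuts}\label{sec:chains}

The \emph{sides} of a bridge are the two parts into which it splits its component. For a vertex $x$ of $H$, let $Q(x)$ be its component after deleting all bridges. Two edges which are not bridges are \emph{in series} if every cycle through one of them contains the other. For distinct edges this means that together they form an edge-cut. It is an equivalence relation, whose classes we call \emph{series classes}.

Let $K\ge2$. A \emph{$K$-link} is either a bridge whose two sides have volume greater than $K$, or an edge whose series class has more than $K$ edges. An oriented $K$-link with head $x$ is \emph{active} in two cases:
\begin{itemize}
\item \emph{type 1}: it is not a bridge;
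\item \emph{type 2}: it is a bridge, and $Q(x)$ is incident with at least three bridges.
\end{itemize}
Let $\Lambda_K$ be the number of active oriented $K$-links of $H$.

\begin{prop}\label{prop:links}
For every degree sequence and every $K\ge2$, we have $\E[\Lambda_K]\le CMK^{-1/3}$.
\end{prop}

\subsection{Proof of the bound on links}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
Since $\Lambda_K\le M$, and there are no links when $K\ge M$, we may assume that $1000\le K<M$. Put $J=\lfloor K^{2/3}\rfloor\le K/10$.

\emph{Step 1: most links lie in long chains of small beads.}
Call \emph{nodes} the components of $H$ minus its links. Let $\Gamma$ be the multigraph whose edges are the links and whose vertices are the nodes incident with a link. A \emph{bead} is a node of degree $2$ in $\Gamma$. The two links of a bead are either both bridges or in series.

No edge of a bead separates, within the bead, the endpoints of its two links. Indeed such an edge would be in series with them, or would be a bridge with two sides of volume greater than $K$, so it would be a link. By Menger's theorem,
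\begin{equation}\label{eq:menger}
\text{these two endpoints coincide or are joined by two edge-disjoint paths in the bead.}
\end{equation}

A node of degree $1$ is a side of a link, so there are at most $M/K$ of them. At most $M/(2K)$ series classes consist of links. After deleting one edge from each of them, all remaining links are bridges, so the cycle rank of $\Gamma$ is at most $M/(2K)$. Thus $\sum(\deg_\Gamma-2)\le M/K$. The same sum restricted to degrees at least $3$ is then at most $2M/K$, and the degrees of the nodes which are not beads sum to at most $7M/K$.

If an oriented link $e$ enters a bead, denote this bead by $B(e)$, and let $\sigma e$ be its other link, oriented outwards. The map $\sigma$ is injective. Say that $e$ is \emph{regular} if $e,\sigma e,\dots,\sigma^{J-1}e$ all enter beads, and the volumes of these beads sum to at most $K/8$. The first condition fails for at most $7JM/K$ oriented links. Summed over the other oriented links, these volumes total at most $2JM$, so the second condition fails for at most $16JM/K$ more. If $e$ is regular, then $e,\dots,\sigma^Je$ form a path in $\Gamma$, because a cycle through a link contains more than $K$ links.

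Fix a type, and let $N$ be the number of regular active links of this type. We shall prove that
\begin{equation}\label{eq:N}
J\,\E\big[N(N-2J-4)_+\big]\le2M^2.
\end{equation}
This gives $\E[N]\le2J+4+M\sqrt{2/J}$. Adding the two types and the irregular links, and using $J\le MK^{-1/3}$, we obtain the proposition.

\emph{Step 2: the switching.}
Let $f$ be a regular active link with head $x$. We define an oriented edge $s(f)$ inside $B(f)$ as follows, using a fixed order on half-edges.
\begin{itemize}
\item In type 1, it is the first oriented edge with tail $x$ which is not on one of the two links of $B(f)$. It exists because $x$ lies on a cycle and so has degree at least $3$.
\item In type 2, it is the first oriented bridge with tail in $Q(x)$ which is not on one of these two links. It exists because $f$ is active, and it lies in $B(f)$ because $Q(x)\subset B(f)$.
\end{itemize}
Choose $j\in\{1,\dots,J\}$ and two regular active links $e,f$ of the fixed type, such that $B(f)$ is incident with none of $e,\sigma e,\dots,\sigma^Je$. There are at least $JN(N-2J-4)_+$ choices. Put
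\[e'=\sigma^je,\qquad s=s(f),\qquad X=B(e)\cup\dots\cup B(\sigma^{j-1}e).\]
Give $e$ the head of $e'$, give $s$ the head of $e$, and give $e'$ the head of $s$. This removes the segment $X$ from its chain and inserts it in the edge $s$. Call the results $G'$ and $H'$.

We check that $G'\in\Omega$. In type 2 the three new edges are bridges, so this follows from Lemma~\ref{lem:closure}. In type 1 a cycle of $H$ passes through $e$ and $e'$. Hence each of $H[X]$ and $H-X$, with an extra edge joining its endpoints of $e$ and $e'$, is a minor of $H$. The last operation of Lemma~\ref{lem:closure} turns their disjoint union into $H'$, so $H'\in\cG$. Every cycle of $H'$ through $e$ contains at least $K-J$ edges of the old class of $e$, so $e$ is neither a loop nor a multiple edge. The other two new edges of $G'$ join the moved part to the two distinct ends of a former edge of $G$. Thus $G'$ is simple.

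\emph{Step 3: undoing the switching.}
We claim that $B'=B(f)\cup X$ is a bead of $H'$ for the threshold $K/2$. It is connected, and the only edges leaving it are $f$ and $\sigma f$. These are $(K/2)$-links of $H'$. Indeed, in type 2 they are still bridges, and each of their sides has lost a volume of at most $K/8$. In type 1, the cycles of $H$ and of $H'$ which are not contained in $X$ correspond to each other by rerouting along $e$ and $s$, so their series class has lost at most the $j$ edges $\sigma e,\dots,\sigma^je$.

Now consider an edge inside $B'$, and note that $\vol(B')\le K/4$. If this edge lies on a cycle within $B'$, then its series class is contained in this cycle. Otherwise it is a bridge of $H'[B']$. Property~\eqref{eq:menger} passes from $B(f)$ to $B'$, since a path through $s$ can be rerouted through $X$. So in this case the edge is a bridge of $H'$ with one side contained in $B'$. In neither case is it a $(K/2)$-link, which proves the claim.

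Suppose that we know $G'$ and the names of $e$ and $e'$. Then $B'$ is the node of $H'$, for the threshold $K/2$, which contains the tail of $e'$. There are two possibilities for $f$. Given $f$, the rule defining $s(f)$ selects the same half-edge in $B'$ as it did in $B(f)$; in type 2 this is because $Q(x)$ is unchanged. We can then restore $G$, and $j$ is determined. So each $G'$ arises at most $2M^2$ times, and~\eqref{eq:N} follows.
\end{proof}

\subsection{Uniqueness of the large component}

Let $U_K$ be the total volume of the components of $H$, other than $A_1$, whose volume exceeds $2K$.

\begin{prop}\label{prop:unique}
For every degree sequence and every $K\ge2$, we have $\E[U_K^2]\le C(M^2K^{-1/3}+KM)$.
\end{prop}

\begin{proof}
Let $A$ be a component with $\vol(A)>2K$. A half-edge at $x\in A$ is \emph{good} if its edge is not a bridge. It is also good if its edge is a bridge, the side of $x$ has volume at least $\vol(A)/2$, and $Q(x)$ is incident with at least three bridges.

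Let $c$ be the number of edges of $A$ which are not bridges, and $b$ the number of bridges with a good half. Any other bridge has an end $x$, on a side of volume greater than $K$, such that $Q(x)$ is incident with at most two bridges. Since $x$ has degree neither $1$ nor $2$, $Q(x)$ contains an edge. So there are at most $2c$ such bridges, and $\vol(A)/2\le3c+b$. The number of good half-edges in $A$ is therefore at least $2c+b\ge\vol(A)/3$.

Consequently there are at least $U_K^2/9$ ordered pairs $(h,h')$ of good half-edges in two different components of volume greater than $2K$. For such a pair, let $e$ have head $h$, let $f$ have tail $h'$, and exchange the heads of $e$ and $f$. Then $f$ joins $h'$ to $h$.

If neither edge was a bridge, then $e$ and $f$ are now in series. So either $f$ is an active link, or $e$ is one of at most $2K$ oriented edges determined by $f$. If one of them was a bridge, with good half at $x$, then $f$ is now a bridge with two sides of volume greater than $K$. The side of $x$ is unchanged, so $f$ is active when oriented towards $x$.

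The operation is undone given $e$ and $f$. Hence $\E[U_K^2]/9\le2M\,\E[\Lambda_K]+2KM$, and we conclude by Proposition~\ref{prop:links}.
\end{proof}

\subsection{Most edges cut off a small tree}

Let $W_K$ be the number of edges of $H$ other than the bridges of which one side is a tree with at most $K$ vertices.

\begin{lem}\label{lem:oneend}
If $r=\oP(M)$, then $\limsup_n\E[W_K]/M\le CK^{-1/3}$ for every $K\ge2$.
\end{lem}

\begin{proof}
Since $r\le M$, it suffices to show that $W_K\le\Lambda_K+6Kr$. At most $r$ of the sets $Q(x)$ contain a cycle, and their cycle ranks sum to $r$. After suppressing its vertices of degree $2$, such a set of rank $r'$ is a loop or has minimum degree at least $3$, so it has at most $3r'$ edges. Hence $H$ has at most $3r$ series classes, and at most $3Kr$ edges are neither bridges nor links.

If an oriented link with head $x$ is not active, then $Q(x)$ is incident with at most two bridges and contains a cycle, as in the previous proof. There are at most $2r$ such links.

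The remaining edges counted by $W_K$ are active links, or bridges with a side of volume at most $K$ which contains a cycle. Fix a set $Q(x)$ with a cycle, and consider the sides of volume at most $K$ which contain it. Either they are nested, or two of them cover the whole component. In both cases they correspond to at most $K$ bridges.
\end{proof}

\section{Pendant trees and the giant component}\label{sec:giant}

In Sections~\ref{sec:balance} and~\ref{sec:beta} we assume that $M\to\infty$ and $r=\oP(M)$.

\subsection{The law of the pendant trees}\label{sec:balance}

Let $\T$ be the countable set of finite rooted plane trees, and $\hat\T=\T\cup\{\infty\}$ its one-point compactification. Let $|T|$ be the number of vertices of $T$, with $|\infty|=\infty$. We write $T=[T_1,\dots,T_{k-1}]$ and $\deg T=k$ if the root of $T$ has $k-1$ children, carrying the subtrees $T_1,\dots,T_{k-1}$.

If an oriented edge $e$ of $H$ is a bridge and the side of its head is a tree, let $T(e)\in\T$ be this tree. It is rooted at the head, and children are ordered by the numbers of the half-edges. Otherwise put $T(e)=\infty$. Consider the symmetric random probability measure
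\[q_n=\frac1M\sum_e\delta_{(T(\bar e),\,T(e))}\]
on the compact space $\hat\T^2$, whose generic point we denote by $(S,T)$. We work along a subsequence on which $q_n$ converges in distribution to some $q$, the parameter $\beta$ tends to some $\beta_*\in[0,\infty]$, and $n_k/M\to p_k$ for every $k\neq2$. Put $p_2=0$ and $\eta=1-\sum_kkp_k\ge0$.

All the sets at which we evaluate $q_n$ are both open and closed, so their masses are continuous functions of the measure. Since $q_n(|S|>K,|T|>K)=2W_K/M$, Lemma~\ref{lem:oneend} gives $q(\infty,\infty)=0$ almost surely. Put $\alpha=q(\T\times\T)$.

\begin{lem}\label{lem:GW}
Almost surely there is a probability measure $\pi$ on $\T$ such that, for all $S,T\in\T$,
\[q(S,T)=\alpha\,\pi(S)\pi(T)\qquad\text{and}\qquad q(\infty,T)=\frac{1-\alpha}2\,\pi(T).\]
Moreover the numbers $w_k=\pi(\deg T=k)$ satisfy $\sum_k(k-1)w_k\le1$.
\end{lem}

\begin{proof}
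For $U\in\T$, put $z_n(U)=q_n(\hat\T\times\{U\})$. Let $x_n(U)$ be one of the two functions
\[\text{(a)}\quad q_n(S,U),\qquad\qquad\text{(b)}\quad z_n([T_1,\dots,T_{i-1},U,T_{i+1},\dots,T_{k-1}]),\]
where the other trees are fixed and finite. Then $Mx_n(U)$ counts occurrences of a fixed tree, with a marked oriented edge $e$ such that $T(e)=U$. In case (a) an occurrence is a component. In case (b) it is the tree $T(e_0)$ of an oriented edge $e_0$. Fix $U,U'\in\T$ and set
\[D_n=x_n(U)z_n(U')-x_n(U')z_n(U).\]
We claim that $\E[D_n^2]=O(1/M)$, where the implicit constants depend on the fixed trees.

Observe that, for a fixed $V\in\T$, a given vertex lies in the tree $T(g)$ for only $O(1)$ oriented edges $g$ with $T(g)=V$. Indeed it is joined to the head of $g$ by a path of bounded length whose vertices have bounded degree.

Let $P$ count the pairs formed by an occurrence for $x_n(U)$ and an oriented edge $f$ with $T(f)=U'$, such that the two trees are disjoint and, in case (b), $f\neq\bar e_0$. Define $P'$ in the same way with $U$ and $U'$ exchanged. By the observation,
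\[P-P'=M^2D_n+O(M).\]
Exchanging the heads of $e$ and $f$ swaps two pendant trees, so the result is in $\Omega$. This is a bijection between the elements of $\Omega$ equipped with a pair counted by $P$ and those equipped with a pair counted by $P'$. Apart from the two modified edges, $T(g)$ can change from or to $V$ only if this tree contains one of their endpoints. So, by the observation again, the exchange modifies $D_n$ by $O(1/M)$. Therefore $\E[PD_n]=\E[P'D_n]+O(M)$, and the claim follows.

In the limit, with the obvious notation, $x(U)z(U')=x(U')z(U)$ almost surely, simultaneously for all choices of the trees. By symmetry, and since $q(\infty,\infty)=0$, the total mass of $z$ is $\alpha+(1-\alpha)/2>0$. Let $\pi$ be $z$ divided by this mass. Summing over $U'$ gives
\[x(U)=\pi(U)\sum_{U'\in\T}x(U').\]
In case (a) this reads $q(S,U)=\pi(U)\,q(\{S\}\times\T)$. Summing over $S$ and using symmetry yields $q(\{U\}\times\T)=\alpha\pi(U)$, and the two formulae follow. In case (b), applied to each child in turn, it gives
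\[\pi([T_1,\dots,T_{k-1}])=w_k\,\pi(T_1)\cdots\pi(T_{k-1}).\]
Thus $\pi(T)$ is the probability that a Galton--Watson tree with offspring law $(w_{j+1})_{j\ge0}$ equals $T$. As $\pi(\T)=1$, this tree is almost surely finite, so its mean offspring is at most $1$.
\end{proof}

\subsection{Identification of the parameter}\label{sec:beta}

\begin{lem}\label{lem:beta}
Almost surely, $\alpha=1/(1+2\beta_*)$, and $\alpha w_k/k=p_k/(1+\beta_*k)$ for every $k$.
\end{lem}

\begin{proof}
We first count the vertices of degree $k\ne2$. Fix $K$ and $L\ge2kK$. Such a vertex which lies in a tree component with at most $L$ vertices is the head of exactly $k$ oriented edges with $|T(\bar e)|+|T(e)|\le L$.

Any other such vertex is the head of at most one oriented edge with $|T(e)|\le kK$, because two such trees would cover its component. It is the head of at least one unless it is incident with an edge counted by $W_K$. Indeed, either an incoming edge has $|T(e)|\le K$, or all outgoing edges do. Hence
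\[\Big|\frac{n_k}M-\frac1k\,q_n\big(\deg T=k,\,|S|+|T|\le L\big)-q_n\big(\deg T=k,\,|T|\le kK,\,|S|+|T|>L\big)\Big|\le\frac{2W_K}M.\]
Take expectations and let $n$, then $L$, then $K$ tend to infinity. By Lemmas~\ref{lem:oneend} and~\ref{lem:GW}, almost surely
\[p_k=\frac{\alpha w_k}k+\frac{(1-\alpha)w_k}2.\]
Put $b=(1-\alpha)/(2\alpha)\in[0,\infty]$. Then $\alpha=1/(1+2b)$ and $\alpha w_k/k=p_k/(1+bk)$. It remains to show that $b=\beta_*$.

To this end we count components. In a tree the numbers $2-d_v$ sum to $2$. So the number of tree components with at most $L$ vertices is
\[\frac M2\sum_k\frac{2-k}k\,q_n\big(\deg T=k,\,|S|+|T|\le L\big).\]
There are at most $r+M/L$ other components. On the other hand, by~\eqref{eq:euler}, $2\kappa/M$ tends in probability to $2\sum_kp_k-1=\sum_k(2-k)p_k-\eta$. Letting $n$ and then $L$ tend to infinity, we get $\sum_k(2-k)p_k/(1+bk)=\sum_k(2-k)p_k-\eta$, that is,
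\begin{equation}\label{eq:b}
\eta+\sum_k(k-2)p_k\,\frac{bk}{1+bk}=0.
\end{equation}

For $x\in(0,\infty]$, the quantity $(k-2)(1+2x)/(1+xk)$ tends to $2+1/x$ as $k\to\infty$. Thus $\Phi(x)/M$ converges to
\[\varphi(x)=\eta\Big(2+\frac1x\Big)+\sum_kk(k-2)p_k\,\frac{1+2x}{1+xk}.\]
This function is strictly decreasing, because $\eta+\sum_kkp_k=1$ and $p_2=0$.

If $b>0$, then multiplying~\eqref{eq:b} by $2+1/b$ gives $\varphi(b)=0$. For any fixed $x\in(0,\infty)$ different from $b$, the number $\Phi(x)$ therefore eventually has the sign of $b-x$, so $\beta_*=b$.

If $b=0$, then $\eta=0$ by~\eqref{eq:b}, and $w_k=kp_k$. Lemma~\ref{lem:GW} gives $\sum_kk(k-2)p_k\le0$. So $\varphi(x)<0$ for all $x>0$, and $\beta_*=0$.
\end{proof}

\subsection{The size of the giant component}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Note that $M\to\infty$. Every component of $H$ other than $A_1$ has volume at most $2K+U_K$, for any $K$. By Proposition~\ref{prop:unique}, the largest of these volumes is $\oP(M)$. We claim that
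\begin{equation}\label{eq:A1}
\vol(A_1)=\rho_2M+\oP(M),\qquad \#\{v\in A_1:d_v=k\}=\rho_kn_k+\oP(M)\quad(k\neq2).
\end{equation}
It suffices to prove~\eqref{eq:A1}, and the theorem, along a further subsequence of any given subsequence. So we may assume that either $m\ge n$ for all $n$, or $m<n$ for all $n$.

If $m\ge n$, then $\rho_k=1$, and $\kappa=\oP(M)$ by~\eqref{eq:euler} and Proposition~\ref{prop:dichotomy}. Since $M-\vol(A_1)\le U_K+2K\kappa$, the claim follows from Proposition~\ref{prop:unique}.

If $m<n$, then $r=\oP(M)$ for the same reason, and we pass to a subsequence as in Section~\ref{sec:balance}. For an integer $K$, compare the complement of $A_1$ with the union of the tree components which have at most $K+1$ vertices, that is, volume at most $2K$. Their symmetric difference has volume at most $U_K+2Kr+2K$. The second set has volume $Mq_n(|S|+|T|\le K+1)$, and it contains $\frac Mk\,q_n(\deg T=k,\,|S|+|T|\le K+1)$ vertices of degree $k$. Divide by $M$, and let $n$ and then $K$ tend to infinity. By Proposition~\ref{prop:unique} the symmetric difference is negligible, and the two quantities tend to $\alpha$ and $\alpha w_k/k$. These are deterministic by Lemma~\ref{lem:beta}, and their values give~\eqref{eq:A1}.

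We now apply Lemma~\ref{lem:two}. In both cases $\min\{r/M,1-v_{A_1}\}\to0$ in probability, so $N(A_1)=\rho_2n_2+\oP(n)$. The component of $G$ which contains $A_1$ thus has $\rho_kn_k+\oP(n)$ vertices of degree $k$, for every $k$. At most $Cn/k$ vertices have degree greater than $k$, so we may sum these estimates over $k$. By Lemma~\ref{lem:two} again, the largest of the other components of $G$ has $\oP(n)$ vertices. If $\cC$ does not contain $A_1$, then both of these components are of size $\oP(n)$, and the same estimates hold for $\cC$.
\end{proof}

\subsection{Arbitrary degree sequences}\label{sec:criterion}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
We show that $R/M\to0$ implies $|\cC|=\oP(n)$, and that $\liminf R/M>0$ implies the tightness of $n/|\cC|$. The converses follow by passing to subsequences. Recall the index $j$ in the definition of $R$.

We first relate $R$ to $\beta$. If $\Phi(0)\le0$, then $\beta=0$, and $R=\Delta\le2+\sqrt M$ because $\Delta(\Delta-2)\le n_1$. Suppose now that $\Phi(0)>0$, so that $d_j\ge3$. The positive terms $d_i(d_i-2)$ with $i<j$ sum to at most $n_1$. Hence $M\le2n_1+R$ and
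\[\Phi(x)\le-\frac{x}{1+x}\,n_1+\Big(2+\frac1x\Big)R.\]
So $R/M\to0$ implies $\beta\to0$.

Next suppose that $R\ge\varepsilon M$. Put $L=2+4/\varepsilon$ and $F(x)=\Phi(x)/(1+2x)$, and note that $(d-2)/(1+xd)$ increases with $d$. If $d_j\ge L$, then $F(1/L)\ge R(L-2)/2-M>0$. If $d_j<L$, then
\[(1+xL)F(x)\ge(n_1+R-L)-(1+xL)n_1\ge\varepsilon M-L-xLM,\]
which is positive for $x=\varepsilon/(2L)$ and $M$ large. So $\liminf R/M>0$ implies $\liminf\beta>0$.

Consider now a sequence with $\Delta\ge\varepsilon M$. Then $F(x)\ge\Delta(\Delta-2)/(1+x\Delta)-M$, which is eventually positive at $x=\varepsilon/2$. So $\beta\ge\varepsilon/2$. Moreover $\vol(A_1)\ge\varepsilon M$, whence $|\cC|\ge\varepsilon M/C$ by Mader's theorem, and $|\cC|\ge\varepsilon(n_2-M)/2-\oP(n)$ by Lemma~\ref{lem:two}. As $n\le n_2+M$, the ratio $n/|\cC|$ is tight.

If $\beta\to0$, it follows that $\Delta=o(M)$, and Theorem~\ref{thm:main} gives $|\cC|\le2\beta m+\oP(n)=\oP(n)$. If $\liminf\beta>0$, pass to a subsequence along which $\Delta/M$ converges. When the limit is positive we have just proved tightness. When it is zero, Theorem~\ref{thm:main} gives $|\cC|\ge\rho_1n+\oP(n)$.
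\end{proof}

The formula of Theorem~\ref{thm:main} can fail when a degree is macroscopic. Take one vertex of degree $t$, together with $t$ vertices of degree $1$ and $t^3$ of degree $2$. Then $\beta=(t-3)/2$, and the formula would give $|\cC|\sim n$. Here every pairing $H$ of the $2t$ half-edges belongs to $\cG$. Given the number $N=t^3-\oP(t^3)$ of vertices of degree $2$ outside the cycle components, a pairing with $i$ loops has probability proportional to $\binom{N-2i+t-1}{t-1}$. Up to a factor $1+o(1)$, this does not depend on $i\le t/2$. So $H$ is asymptotically a uniform pairing, and $t/4+\oP(t)$ of its $t$ edges join two leaves. By~\eqref{eq:load}, $|\cC|=3n/4+\oP(n)$.

\subsection{Connectivity}

The last proof combines the counting scheme of~\cite{MSW} with a switching on short cycles, in the spirit of~\cite{Dow}. It takes place in $G$ itself.

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
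Let $G_D$ be the subgraph induced by the vertices of degree at most $D$. Its number of edges is at most $Dn/2$, and exceeds its number of vertices by at least $\varepsilon n/2$. By Lemma~\ref{lem:separator}, for some integer $\ell=\ell(\varepsilon,D,\cG)$ we can delete at most $\varepsilon n/4$ edges of $G_D$ and leave components with at most $\ell$ edges. What remains has cycle rank at least $\varepsilon n/4$. So at least $\varepsilon n/2$ oriented edges lie on a cycle of $G_D$ of length at most $\ell$.

Choose such an oriented edge $e$, and an oriented edge $f$ in another component of $G$. There are at least $n-|\cC|$ choices for $f$. Exchange their heads. The result is in $\Omega$, and it has exactly one component fewer since $e$ was on a cycle.

To undo the operation it suffices to know the tail half-edge of $e$ and its old head half-edge. There are at most $Dn$ possibilities for the former. The rest of the short cycle still joins them, so there are then at most $D^{\ell+1}$ possibilities for the latter. Let $\kappa_G$ be the number of components of $G$, and $\lambda=2D^{\ell+2}/\varepsilon$. For every $i\ge1$ we obtain
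\[i\,\P(\kappa_G=i+1)\le\E\big[(n-|\cC|)\mathbf 1_{\{\kappa_G=i+1\}}\big]\le\lambda\,\P(\kappa_G=i).\]
Summing the second inequality over $i$ gives $\E[n-|\cC|]\le\lambda$. By induction, $\P(\kappa_G=i+1)\le\P(\kappa_G=1)\lambda^i/i!$, whence $\P(\kappa_G=1)\ge\mathrm e^{-\lambda}$.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{Ald} D.~Aldous. Asymptotic fringe distributions for general families of random trees. \emph{Ann. Appl. Probab.} 1 (1991).

\bibitem{BR} B.~Bollob\'as and O.~Riordan. An old approach to the giant component problem. \emph{J. Combin. Theory Ser. B} 113 (2015).

\bibitem{Cha} S.~Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields} 138 (2007).

\bibitem{DDSV} K.~Diks, H.~Djidjev, O.~S\'ykora and I.~Vr\v{t}o. Edge separators of planar and outerplanar graphs with applications. \emph{J. Algorithms} 14 (1993).

\bibitem{Dow} C.~Dowden. Random planar graphs with bounds on the maximum and minimum degrees. \emph{Graphs Combin.} 27 (2011). arXiv:1101.5288.

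\bibitem{JL} S.~Janson and M.~Luczak. A new approach to the giant component problem. \emph{Random Structures Algorithms} 34 (2009).

\bibitem{JPRR} F.~Joos, G.~Perarnau, D.~Rautenbach and B.~Reed. How to determine if a random graph with a fixed degree sequence has a giant component. \emph{Probab. Theory Related Fields} 170 (2018). arXiv:1601.03714.

\bibitem{JLS} G.~Joret, W.~Lochet and M.~T.~Seweryn. Edge separators for graphs excluding a minor. \emph{Electron. J. Combin.} 30 (2023). arXiv:2212.10998.

\bibitem{KL} M.~Kang and T.~{\L}uczak. Two critical periods in the evolution of random planar graphs. \emph{Trans. Amer. Math. Soc.} 364 (2012).

\bibitem{KM} M.~Kang and M.~Missethan. Local limit of sparse random planar graphs. arXiv:2101.11910.

\bibitem{KMS} M.~Kang, M.~Mo{\ss}hammer and P.~Spr\"ussel. Phase transitions in graphs on orientable surfaces. \emph{Random Structures Algorithms} 56 (2020).

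\bibitem{LP} T.~{\L}uczak and B.~Pittel. Components of random forests. \emph{Combin. Probab. Comput.} 1 (1992).

\bibitem{Mad} W.~Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Math. Ann.} 174 (1967).

\bibitem{MSW} C.~McDiarmid, A.~Steger and D.~Welsh. Random planar graphs. \emph{J. Combin. Theory Ser. B} 93 (2005).

\bibitem{McK} B.~D.~McKay. Subgraphs of random graphs with specified degrees. \emph{Congr. Numer.} 33 (1981).

\bibitem{MR1} M.~Molloy and B.~Reed. A critical point for random graphs with a given degree sequence. \emph{Random Structures Algorithms} 6 (1995).

\bibitem{MR2} M.~Molloy and B.~Reed. The size of the giant component of a random graph with a given degree sequence. \emph{Combin. Probab. Comput.} 7 (1998).

\bibitem{NRR1} M.~Noy, C.~Requil\'e and J.~Ru\'e. Further results on random cubic planar graphs. \emph{Random Structures Algorithms} 56 (2020).

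\bibitem{NRR2} M.~Noy, C.~Requil\'e and J.~Ru\'e. Enumeration of labelled $4$-regular planar graphs II: asymptotics. arXiv:2001.05943.

\end{thebibliography}
}

\end{document}
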